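\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Sharp Scaling of the Lyapunov Exponent]{Sharp Scaling of the Lyapunov Exponent for Galerkin--Navier--Stokes with Hypoelliptic Forcing}
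\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Galerkin truncations of the 2D Navier--Stokes equations on the square torus, with viscosity $\nu$ and a fixed hypoelliptic white-in-time force. For every large cutoff we prove that the top Lyapunov exponent of the unique invariant measure satisfies
$\nu^{-1/2}(\ln \nu^{-1})^{-C}\le\lambda_\nu\le C\nu^{-1/2}$
as $\nu\to0$. Up to logarithms, nearby solutions therefore separate on the turnover time scale. The previously known lower bound was $\lambda_\nu/\nu\to\infty$. The main step is a result about the deterministic truncated Euler equations: their flow stretches tangent vectors by a factor $e^n$, in a time polynomial in $n$, on a set whose volume is only polynomially small. We prove this by finding a strongly kicked, transversally neutral subsystem near the highest Fourier modes.
\end{abstract}

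\maketitle
\tableofcontents

\section{Introduction}

Sensitive dependence on initial conditions is one of the basic features expected of a fluid at high Reynolds number. For randomly forced models it is measured by the top Lyapunov exponent, whose sign has recently been determined in a number of cases \cite{BBPS,BPS,CZH,BBPS2,HS}. Its size is much less well understood. Asymptotics are available when the underlying motion is explicit, for instance integrable \cite{BG,triad} or Gaussian \cite{CZH,HS}. In this paper we find the size of the exponent, up to logarithms, for the truncated Navier--Stokes equations in the uniquely ergodic regime, where neither the invariant measure nor the inviscid dynamics is explicit.

\subsection{Motivation}

Under a fixed white-in-time force, a stationary solution with viscosity $\nu$ has amplitude of order $\nu^{-1/2}$. Its turnover time is of order $\nu^{1/2}$, and one easily obtains $\lambda_\nu\lesssim\nu^{-1/2}$. The question is whether solutions really separate this quickly.

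Hairer and Stacy \cite[Thm~3.1, Rem.~3.2]{HS} show that they do for one degenerate forcing. When only the modes with $|k|=5$ are forced, the truncated equation has an Ornstein--Uhlenbeck solution, and the exponent along it is asymptotic to a positive multiple of $\nu^{-1/2}$. Their proof uses the fact that this solution drifts slowly through steady states of the Euler equation. A hypoelliptic force destroys this structure, since the invariant measure then has a positive density.

For hypoelliptic forces, Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS} and Bedrossian and Punshon-Smith \cite{BPS} proved that $\lambda_\nu/\nu\to\infty$. This gives positivity, but it is compatible with $\lambda_\nu\to0$, and it is a factor of about $\nu^{3/2}$ away from the upper bound. The problem of gaining some power of $\nu$ is raised in \cite[Sec.~1.3]{BBPS}, and the lack of sharp asymptotics is also pointed out in \cite[Sec.~1.3]{HS}. We close the gap up to logarithms. The following is a special case of Theorem~\ref{thm:main}.

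\begin{thm}\label{thm:informal}
Truncate the 2D Navier--Stokes equations on the square torus to the modes with $\|k\|_\infty\le N$, where $N\ge392$. Force a set of modes containing $\pm(1,0)$ and $\pm(1,1)$ by independent white noises with fixed nonzero amplitudes. Then there is $C>0$ such that, for all small $\nu$,
\[
\nu^{-1/2}(\ln\nu^{-1})^{-C}\le\lambda_\nu\le C\nu^{-1/2}\,.
\]
\end{thm}

In turnover units the noise has variance $\eps=\nu^{3/2}$, and the theorem says that the exponent decays more slowly than any power of $\eps$. This separates the model from randomly perturbed integrable systems, where the interplay of noise and shear produces a power of $\eps$ \cite{BG}. To prove it one has to find exponential stretching in the inviscid equation itself, and on a large set. An unstable equilibrium or a horseshoe is not enough: the points that follow such a set for long enough to be stretched by $e^n$ occupy a volume which is exponentially small in $n$. We construct sets of polynomially small volume with this amount of stretching (Theorem~\ref{thm:euler}).

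\subsection{Proof Strategy}

The argument has the following steps.
\begin{enumerate}
\item By \cite{BBPS,BPS}, the stationary law of the tangent direction cannot concentrate below a scale which is polynomial in $\eps$. An entropy inequality then shows that stretching by a large power of $\eps^{-1}$ always contributes to the exponent. Since volume is almost preserved, the rest of the dynamics costs only $O(\eps)$. It is thus enough to produce stretching by $e^n$ with $n\approx\ln\eps^{-1}$.
\item We work near a steady state supported on the four corner modes $(\pm N,\pm N)$. The truncation splits the linearised operator there into blocks of size at most four, with explicit imaginary eigenvalues. We average over these fast oscillations.
\item The averaged equation has a four-dimensional invariant manifold, on which it describes a fast charged particle in a constant magnetic field and a periodic potential. At every quarter turn the particle crosses a resonance and receives a kick. Most kicks stretch tangent vectors by a power of $n$, and successive kicks are aligned so that they do not cancel.
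\item All remaining directions grow by at most $1+O(1/n)$ per quarter turn. This is where we need detailed information on the resonances of the Euler nonlinearity.
\item Solutions in a polynomially thin neighbourhood of the manifold therefore stay near it for $n$ quarter turns. By conservation of volume, most of them receive only strong kicks.
\end{enumerate}

Several of the ingredients are classical. The entropy inequality in the first step is a variant of those of Ledrappier \cite{Led} and Baxendale \cite{Bax}. Averaging and scattering on resonances are described in \cite[Ch.~6]{AKN}. The map in the third step is a relative of the kicked Harper map, or web map \cite{ZSUC}, at large kick strength. The principle that strong expansion outside a small set survives extremely weak noise is taken from the work of Blumenthal, Xue and Young \cite{BXY} on the standard map. What is new is that the truncated Euler equations, which have no large parameter, contain such maps with arbitrarily strong kicks and with neutral transverse dynamics.

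\subsection{Related Problems}

We do not remove the logarithm. By upper semicontinuity of the exponent and the density bounds of \cite{BL}, doing so would show that the truncated Euler flow has a positive Lyapunov exponent on a set of positive volume. The corresponding statement is a well-known open problem even for the standard map.

Our constants depend on $N$ and the construction uses the cutoff, so we make no claim about the untruncated equation. For that equation, see \cite{nonunique} on non-uniqueness of invariant measures under degenerate forcing, a question going back to \cite{HM}, and \cite{strange} on positivity of the top exponent.

\subsection{Outline}

Section~\ref{sec:setup} contains the precise statements and Section~\ref{sec:applications} gives two consequences. In Section~\ref{sec:main} we deduce the main theorem from the deterministic one, which is proved in Section~\ref{sec:euler}. Three elementary lemmas are collected in Section~\ref{sec:appendix}.

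\section{Main Theorem}\label{sec:setup}

Let $\Z^2_{\star,N}=\{k\in\Z^2\mid 0<\|k\|_\infty\le N\}$ and
\[
\CH=\{w\colon\Z^2_{\star,N}\to\C\mid w_{-k}=\overline{w_k}\}\,,\qquad |w|^2=\sum_k|w_k|^2\,.
\]
This is a real vector space of dimension $D=4N(N+1)$. Set $(Aw)_k=|k|^2w_k$ and
\[
B(w,w')_k=\frac12\sum_{l+l'=k}\beta(l,l')\,w_lw'_{l'}\,,\qquad
\beta(l,l')=(l\times l')\bigl(|l'|^{-2}-|l|^{-2}\bigr)\,,
\]
where $l\times l'=l_1l_2'-l_2l_1'$ and all wavevectors lie in $\Z^2_{\star,N}$. The form $B$ is symmetric, and we write $B(w)=B(w,w)$. The conventions of \cite{BPS,HS} differ from this one by constant factors, which are removed by rescaling $w$. The vector field $B$ is divergence free and conserves both $\sum|w_k|^2$ and $\sum|k|^{-2}|w_k|^2$.

Fix a set $\CK=-\CK\subset\Z^2_{\star,N}$. Let $W$ be an $\CH$-valued Wiener process with $W_k=0$ for $k\notin\CK$. For $k\in\CK$, the real and imaginary parts of $W_k$ are Brownian motions with arbitrary fixed positive variances, independent apart from the relation $W_{-k}=\overline{W_k}$. We study
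\begin{equation}\label{eq:ns}
dw=\bigl(B(w)-\nu Aw\bigr)\,dt+dW_t
\end{equation}
under the hypotheses of \cite[Thm~1.1]{BPS}.

\begin{ass}\label{as:hypo}
One has $N\ge392$. Every point of $\Z^2_{\star,N}$ can be reached from $\CK$, within $\Z^2_{\star,N}$, by finitely many steps $l\mapsto l+k$ with $k\in\CK$ and $\beta(l,k)\ne0$.
\end{ass}

The second condition holds whenever $\CK$ contains $\pm(1,0)$ and $\pm(1,1)$, see \cite{EM} and \cite[Sec.~1.2]{BPS}. Under Assumption~\ref{as:hypo}, equation \eqref{eq:ns} generates a stochastic flow of diffeomorphisms and has a unique invariant measure. For almost every initial condition, the limit
\[
\lambda_\nu=\lim_{t\to\infty}\frac1t\ln\Bigl\|\frac{\partial w(t)}{\partial w(0)}\Bigr\|
\]
exists almost surely and is a deterministic constant.

\begin{thm}\label{thm:main}
Under Assumption~\ref{as:hypo}, there are $C,\nu_0>0$ such that
\begin{equation}\label{eq:main}
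\nu^{-1/2}(\ln\nu^{-1})^{-C}\le\lambda_\nu\le C\nu^{-1/2}\qquad\text{for all }\nu\in(0,\nu_0)\,.
\end{equation}
\end{thm}

The proof, given in Section~\ref{sec:main}, rests on the following deterministic statement. The choice $F=0$ corresponds to the truncated Euler equations.

\begin{thm}\label{thm:euler}
Let $N\ge392$. There is $C>0$ such that, for every large integer $n$, there is a time $T\le n^C$ with the following property. Let $F(t,w)$ and $D_wF(t,w)$ be continuous and bounded by $n^{-C}$ on $[0,T]\times\{|w|\le2\}$. Then the set of initial conditions for which the solution of
\begin{equation}\label{eq:perturbed}
\dot w=B(w)+F(t,w)
\end{equation}
satisfies $\sup_{t\le T}|w(t)|<2$ and $\|\partial w(T)/\partial w(0)\|\ge e^n$ has Lebesgue measure at least $n^{-C}$.
\end{thm}

\begin{rem}
The threshold $392$ comes from the computer-assisted verification of H\"ormander's condition for the projective process in \cite{BPS}. We use that result only through Theorem~\ref{thm:known} below. The proof of Theorem~\ref{thm:euler} is by hand and does not rely on it.
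\end{rem}

\section{Applications}\label{sec:applications}

\subsection{Lyapunov Dimension}

Let $\lambda_\nu=\lambda_1\ge\dots\ge\lambda_D$ be the Lyapunov spectrum of \eqref{eq:ns}. The Lyapunov (or Kaplan--Yorke) dimension is $\dim_\nu=j+(\lambda_1+\dots+\lambda_j)/|\lambda_{j+1}|$, where $j$ is the largest index for which the partial sum is nonnegative.

\begin{cor}
Under Assumption~\ref{as:hypo}, there is $C>0$ such that $C^{-1}\nu^{3/2}\le D-\dim_\nu\le\nu^{3/2}(\ln\nu^{-1})^C$ for all small $\nu$.
\end{cor}

\begin{proof}
The exponents sum to $-\nu\tr A$, so $\lambda_1/(D-1)\le|\lambda_D|\le(D-1)\lambda_1+\nu\tr A$. For small $\nu$ it follows from \eqref{eq:main} that $j=D-1$. Then $D-\dim_\nu=\nu\tr A/|\lambda_D|$, and we apply \eqref{eq:main} again.
\end{proof}

\subsection{Forcing on a Sublattice}

When the forced modes generate a proper sublattice, the dynamics on the corresponding invariant subspace is in general nonlinear, and the method of \cite{HS} does not apply directly \cite[Rem.~3.3]{HS}. The top exponent nevertheless has the same order as in the Gaussian case, up to logarithms.

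\begin{cor}
Let $\CK=M\CK'$ for an integer $M\ge2$, where $\CK'$ satisfies Assumption~\ref{as:hypo} with cutoff $\lfloor N/M\rfloor$. Then \eqref{eq:main} holds for the top exponent of \eqref{eq:ns} with respect to the invariant measure carried by the modes in $M\Z^2$.
\end{cor}

\begin{proof}
Since $\beta(Ml,Ml')=\beta(l,l')$, the restriction of \eqref{eq:ns} to these modes is the same equation with cutoff $\lfloor N/M\rfloor$ and viscosity $M^2\nu$. This gives the lower bound. The proof of the upper bound \eqref{eq:upper} applies to any invariant measure.
\end{proof}

The stretching found here is tangent to the invariant subspace, so it does not decide the sign of the transverse exponent.

\section{Proof of Main Theorem}\label{sec:main}

Set $\eps=\nu^{3/2}$. The process $\nu^{1/2}w(\nu^{1/2}t)$ solves, in law,
\begin{equation}\label{eq:rescaled}
dw=\bigl(B(w)-\eps Aw\bigr)\,dt+\sqrt\eps\,dW_t\,,
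\end{equation}
whose top exponent is $\lambda^\eps=\nu^{1/2}\lambda_\nu$. In this section we work with \eqref{eq:rescaled}, and implicit constants are independent of $\eps$. Write $\mu^\eps$ for the invariant measure, $J_t=\partial w_t/\partial w_0$, and $v_t=J_tv_0/|J_tv_0|\in S^{D-1}$ for the projective process. It\^o's formula for $|w|^2$ gives $\int|w|^2d\mu^\eps\lesssim1$. Since $\ln\|J_t\|\lesssim\int_0^t|w_s|\,ds$, we obtain
\begin{equation}\label{eq:upper}
\lambda^\eps\lesssim1\,,
\end{equation}
which is the upper bound in \eqref{eq:main}. For the lower bound we use the following known results.

\begin{thm}[\cite{BL,BBPS,BPS}]\label{thm:known}
Under Assumption~\ref{as:hypo}, there is $r>1$ such that the following holds for all small $\eps$.
\begin{enumerate}[label=(\alph*)]
\item The density of $\mu^\eps$ is bounded below on $\{|w|\le3\}$ by a positive constant independent of $\eps$.
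\item The process $(w_t,v_t)$ has a stationary density $f$ on $\CH\times S^{D-1}$, and
\[
\|f\|^2_{L^r(\{|w|\le3\}\times S^{D-1})}\lesssim1+\eps^{-1}\bigl(D\lambda^\eps+2\eps\tr A\bigr)\,.
\]
\end{enumerate}
\end{thm}

Part (a) is \cite[Thm~1.2]{BL} together with the remark following it. For part (b), Theorems~A and~B of \cite{BBPS} give this bound for a local $W^{s,1}$ norm with $s>0$, and we apply the Sobolev embedding. Their hypotheses are verified for \eqref{eq:rescaled} in \cite{BPS}.

The next lemma shows that sufficiently large stretching cannot be undone.

\begin{lem}\label{lem:entropy}
There are $a,C>0$ such that, for all small $\eps$ and all $T>0$, the stationary solution of \eqref{eq:rescaled} satisfies
\[
6T\bigl(D\lambda^\eps+2\eps\tr A\bigr)\ge\Prb\bigl(|w_0|\le3,\ |w_T|\le3,\ \|J_T\|\ge\eps^{-2a}\bigr)-C\eps\,.
\]
\end{lem}

\begin{proof}
Let $(w_0,v_0)$ have density $f$ and be independent of $W$. For a fixed noise path, $(w_0,v_0)\mapsto(w_T,v_T)$ is a diffeomorphism with Jacobian $(\det J_T)^2|J_Tv_0|^{-D}$, and $\det J_T=e^{-\eps T\tr A}$. By a change of variables, the almost surely positive random variable
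\[
Z=\frac{f(w_T,v_T)}{f(w_0,v_0)}\,\frac{e^{-2\eps T\tr A}}{|J_Tv_0|^D}
\]
satisfies $\E Z\le1$. The quantity $\ln|J_tv_0|$ is the time integral of an integrable stationary process, so $\E\ln|J_Tv_0|\le\lambda^\eps T$ by the ergodic theorem.

Let $Y=\ln f(w_T,v_T)-\ln f(w_0,v_0)$. Its positive part is integrable, because $Z$ and $\ln|J_Tv_0|$ are. The two terms in $Y$ have the same law. Truncating both at $\pm M$ and letting $M\to\infty$, monotone convergence gives $\E Y^-=\E Y^+$. Hence $\E Y=0$, and
\begin{equation}\label{eq:entropy}
T\bigl(D\lambda^\eps+2\eps\tr A\bigr)\ge-\E\ln Z\ge\E(Z-1-\ln Z)\ge\tfrac16\,\Prb(Z\le\tfrac12)\,.
\end{equation}

Choose $a>1$ by $a(1-1/r)=3/2$. By Theorem~\ref{thm:known}(b), \eqref{eq:upper} and H\"older's inequality, a subset of $\{|w|\le3\}\times S^{D-1}$ of volume $O(\eps^a)$ has stationary probability $O(\eps)$. The set $\{f>\eps^{-a}\}$ has volume at most $\eps^a$. For fixed $w_0$ and a fixed noise path, the unit vectors with $|J_Tv_0|<\eps^a\|J_T\|$ lie within distance $O(\eps^a)$ of an equator. Consequently, on $\{|w_0|\le3,|w_T|\le3\}$ and outside an event of probability $O(\eps)$, we have
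\[
f(w_T,v_T)\le\eps^{-a}\,,\qquad|J_Tv_0|\ge\eps^a\|J_T\|\,,\qquad f(w_0,v_0)\ge\eps^a\,.
\]
If in addition $\|J_T\|\ge\eps^{-2a}$, then $Z\le\eps^{a(D-2)}\le\frac12$. The claim follows from \eqref{eq:entropy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n=\lceil2a\ln\eps^{-1}\rceil$ and let $T\le n^C$ be given by Theorem~\ref{thm:euler}. The process $y=w-\sqrt\eps\,W$ solves \eqref{eq:perturbed} with
\[
F(t,y)=B(y+\sqrt\eps\,W_t)-B(y)-\eps A(y+\sqrt\eps\,W_t)\,.
\]
For small $\eps$, the event $\sup_{t\le T}|W_t|\le\eps^{-1/4}$ has probability at least $\frac12$. On this event, $F$ and $D_yF$ are $O(\eps^{1/4})$ for $|y|\le2$, which is much smaller than $n^{-C}$. Since $w_0$ is independent of $W$, Theorems~\ref{thm:euler} and~\ref{thm:known}(a) show that the probability in Lemma~\ref{lem:entropy} is $\gtrsim n^{-C}$. Thus $D\lambda^\eps+2\eps\tr A\gtrsim n^{-2C}$. It follows that $\lambda^\eps\gtrsim(\ln\eps^{-1})^{-2C}$, which gives the lower bound in \eqref{eq:main}.
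\end{proof}

\section{Stretching Near the Corner Modes}\label{sec:euler}

We now prove Theorem~\ref{thm:euler}. From here on $n$ is large, and $C$ and all implicit constants depend only on $N$. We set
\[
P=n^{-1}\,,\qquad Q=\sqrt{1-P^2}\,,\qquad K=n^{60}\,,\qquad R=n^{100}\,.
\]

\subsection{Linearisation and averaging}

Let $p=(N,N)$ and $q=(N,-N)$, and call $\pm p,\pm q$ the \emph{corners}. Put $m_k=|k|^{-2}-(2N^2)^{-1}$. This weight vanishes at the corners and is positive elsewhere. We have $\beta(l,l')=(l\times l')(m_{l'}-m_l)$, and $B$ conserves $\sum m_k|w_k|^2$. Let $\langle\cdot,\cdot\rangle$ be the inner product on $\CH$ with weight $1$ at the corners and $m_k$ elsewhere.

Define the steady state $w^*$ by $w^*_{\pm p}=P$, $w^*_{\pm q}=Q$, and $w^*_k=0$ otherwise. The linearisation $L=2B(w^*,\cdot)$ is
\[
(Lw)_k=\sum_{g\text{ corner}}w^*_g\,(g\times k)\,m_{k-g}\,w_{k-g}\,,
\]
where terms with $k-g\notin\Z^2_{\star,N}$ are omitted. It is skew for $\langle\cdot,\cdot\rangle$ and vanishes on the corner modes. The other modes split into the following blocks.

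\begin{itemize}[leftmargin=1.5em]
\item \emph{Pairs.} If $0<|k_1|,|k_2|<N$, then $k$ is coupled only to $k-g$, where $g$ is the corner in the quadrant of $k$. The block vanishes if $|k_1|=|k_2|$, and we then call $k$ a \emph{diagonal point}. Otherwise its eigenvalues are $\pm\ii w^*_g\omega_k\neq0$, where
\[
\omega_k=|g\times k|\sqrt{m_km_{k-g}}\,,
\]
and its eigenvectors do not depend on $n$. Let $\CE_p$ and $\CE_q$ be spanned by these non-diagonal modes with $k_1k_2>0$ and $k_1k_2<0$ respectively.
\item \emph{Chains.} For $0<|i|<N$, the \emph{centre} $(i,0)$ is coupled only to the two \emph{side points} $(i-N\sgn i,\pm N)$. The same holds with the coordinates exchanged. Since $P^2+Q^2=1$, such a block has eigenvalues $0$ and $\pm\ii\hat\omega_{|i|}$, where
\[
\hat\omega_i=Ni\sqrt{m_{(i,0)}m_{(N-i,N)}}\,.
\]
Let $\CE_{\rm ch}$ be the orthogonal complement of $\ker L$ in the sum of these blocks.
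\item \emph{Midpoints.} The modes $(\pm N,0),(0,\pm N)$ span a block $\CE_{\rm mid}$ with eigenvalues $\pm\frac\ii2(Q\pm P)$.
\end{itemize}

Thus $\CH=\ker L\oplus\CE$, with $\CE=\CE_p\oplus\CE_q\oplus\CE_{\rm ch}\oplus\CE_{\rm mid}$. Complex coordinates on $\ker L$ are given by $w_p$, $w_q$ and, for $0<i<N$, by $w_{(i,\pm i)}$, $H_i$ and $V_i$, where
\begin{equation}\label{eq:kernel}
(w_{(i,N)},w_{(i,-N)})=(Q,P)\,H_i\,,\qquad(w_{(N,i)},w_{(-N,i)})=(Q,P)\,V_i\,.
\end{equation}
The orthogonal projection onto $\ker L$ has $H_i=Qw_{(i,N)}+Pw_{(i,-N)}$, and similarly for $V_i$.

Every eigenvalue of $L$ is $\ii$ times a linear combination of $1,P,Q$, with coefficients from a finite set independent of $n$. Since $Q=1-P^2/2+O(P^4)$, the four summands of $\CE$ have disjoint spectra, and
\begin{equation}\label{eq:divisors}
\text{a sum of three eigenvalues of $L$ is either $0$ or of modulus $\gtrsim n^{-2}$.}
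\end{equation}

Define the averaged nonlinearity
\[
\bar B(w,w')=\lim_{t\to\infty}\frac1t\int_0^te^{-sL}B(e^{sL}w,e^{sL}w')\,ds\,.
\]
If $\Pi_\lambda$ denote the spectral projections of $L$, the derivative of $w\mapsto\bar B(w,w)$ at $z\in\ker L$ is
\begin{equation}\label{eq:Mz}
M_z=2\bar B(z,\cdot)=\sum_\lambda\Pi_\lambda\,2B(z,\Pi_\lambda\,\cdot)\,.
\end{equation}
It preserves $\ker L$ and each summand of $\CE$. The averaged equation $\dot w=\bar B(w,w)$ leaves $\ker L$ invariant, and there it reads $\dot w=\Pi_0B(w)$.

\subsection{A four-dimensional invariant manifold}\label{sec:manifold}

To write down $\Pi_0B$, we list the non-collinear triads $l+l'+l''=0$ made of corners, diagonal points and side points.

None contains a corner, since translation by a corner sends a side point to a centre, a diagonal point to a collinear point, or else leaves $\Z^2_{\star,N}$. The sum of two points on parallel sides is on an axis or outside the box. For perpendicular sides, a sum inside the box is, up to the symmetries of the square, $(N,i')-(i,N)$ with $0<i,i'<N$. This is not a side point, and it is a diagonal point only if $i=i'$. Finally, a triad with at most one side point must consist of one point from each diagonal and a side point. Up to signs, this leaves two families.

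\begin{enumerate}[label=(\Roman*),leftmargin=2.2em]
\item The points $l=(i,i)$ and $l'=(i',-i')$, with $i+i'=N$ and $i\ne i'$, together with $l+l'$ or $l-l'$. Their contributions to $B$ are
\begin{align*}
B_l&=2ii'(m_{l'}-m_{l+l'})(w_{l+l'}\bar w_{l'}-w_{l-l'}w_{l'})\,,\\
B_{l'}&=-2ii'(m_l-m_{l+l'})(w_{l+l'}\bar w_l-\bar w_{l-l'}w_l)\,,\\
B_{l+l'}&=-2ii'(m_{l'}-m_l)w_lw_{l'}\,,\qquad B_{l-l'}=2ii'(m_{l'}-m_l)w_l\bar w_{l'}\,.
\end{align*}
By \eqref{eq:kernel}, $(w_{l+l'},w_{l-l'})$ equals $Q(V_{i-i'},H_{i-i'})$ if $i>i'$, and $P(\bar V_{i'-i},\bar H_{i'-i})$ if $i<i'$. In the second case every contribution to $\Pi_0B$ carries a factor $P$.
\item The points $(N,i)$, $(i,N)$ and their difference $(N-i,i-N)$, and the mirror image of this triad in the horizontal axis. The two side points have equal length. Hence such a triad does not act on its diagonal member, and it conserves $|H_i|^2+|V_i|^2$.
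\end{enumerate}

Let $c\in\{1,2\}$ have the parity of $N$. Set $j=(N+c)/2$, $j'=(N-c)/2$ and $k_0=(N-c,c-N)$. We call
\[
H=H_c\,,\quad V=V_c\,,\quad x_1=w_{(j,j)}\,,\quad y_1=w_{(j',-j')}\,,\quad x_2=w_{(j,-j)}\,,\quad y_2=w_{(j',j')}
\]
the \emph{core} coordinates. All other coordinates of $\ker L$, including $w_{k_0}$, are called \emph{outer}. Put
\[
\alpha_1=2jj'(m_{(j,j)}-m_{(c,N)})\,,\qquad\alpha_2=2jj'(m_{(j',j')}-m_{(c,N)})\,,\qquad\gamma=\alpha_2-\alpha_1\,.
\]
These constants are positive because $2j'^2<2j^2<N^2+c^2$. The core equations are
\begin{equation}\label{eq:core}
\begin{aligned}
\dot x_1&=Q\alpha_2(V\bar y_1-Hy_1)\,,\qquad\quad\dot y_1=-Q\alpha_1(V\bar x_1-\bar Hx_1)\,,\\
\dot x_2&=-P\alpha_2(\bar V\bar y_2-Hy_2)\,,\qquad\ \dot y_2=P\alpha_1(\bar V\bar x_2-\bar Hx_2)\,,\\
\dot V&=\Omega H+\Omega'\bar H-Q\gamma x_1y_1+P\gamma\bar x_2\bar y_2\,,\\
\dot H&=-\bar\Omega V-\Omega'\bar V+Q\gamma x_1\bar y_1-P\gamma x_2\bar y_2\,.
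\end{aligned}
\end{equation}
Here $\Omega=Q^2(N^2-c^2)(m_{(c,N)}-m_{k_0})w_{k_0}$ is a nonzero real multiple of $w_{k_0}$, and $\Omega'$ is a multiple of $\bar w_{(N-c,N-c)}$.

We introduce real coordinates $(\vartheta,\eta)$ on an open subset of $\CH$. Define $\vartheta=(\theta_1,\theta_2,S_1,S_2)$, with $\theta_i\in\R/4\pi\Z$, and $\rho_1,\rho_2>0$ by
\begin{align*}
\rho_1e^{-\ii\theta_1/2}&=\sqrt{\alpha_1}\re x_1+\ii\sqrt{\alpha_2}\re y_1\,,&S_1&=R\re(V-H)\,,\\
\rho_2e^{-\ii\theta_2/2}&=\sqrt{\alpha_1}\im x_2+\ii\sqrt{\alpha_2}\im y_2\,,&S_2&=R\re(V+H)\,.
\end{align*}
Fix $\rho_i^*$ by $Q\gamma(\rho_1^*)^2=P\gamma(\rho_2^*)^2=\sqrt{\alpha_1\alpha_2}\,KR^{-2}$, so that $n^{-70}\lesssim\rho_i^*\lesssim n^{-69}$. The remaining coordinates $\eta=(\eta_1,\dots,\eta_4)$ are as follows.
\begin{itemize}[leftmargin=1.5em]
\item $\eta_1=(\rho_1-\rho_1^*,\rho_2-\rho_2^*)$.
\item $\eta_2=(\im H,\im V,\im x_1,\im y_1,\re x_2,\re y_2)$.
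\item $\eta_3$ consists of the outer coordinates, with $w_{k_0}$ measured from the value at which $\Omega=1/R$.
\item $\eta_4$ is the component in $\CE$.
\end{itemize}
On the region $\mathcal U=\{|S|\le2R,\ |\eta|\le n^{-71}\}$, the first three derivatives of this change of coordinates and of its inverse are bounded by $n^C$. Lebesgue measure is a constant multiple of $R^{-2}\rho_1\rho_2\,d\vartheta\,d\eta$.

The manifold $\{\eta=0\}$ is invariant for the averaged equation. Indeed, the list of triads shows that the outer coordinates are constant on it, while \eqref{eq:core} preserves $\eta_2=0$ and then conserves $\rho_1$ and $\rho_2$. In the slow time $\tau=t/R$, the motion on it is
\begin{equation}\label{eq:model}
\theta_1'=a_1S_1\,,\quad\theta_2'=a_2S_2\,,\quad S_1'=S_2+K\sin\theta_1\,,\quad S_2'=-S_1+K\sin\theta_2\,,
\end{equation}
where $(a_1,a_2)=2\sqrt{\alpha_1\alpha_2}\,(Q,P)$. Note that $n^{-1}\lesssim a_i\lesssim1$.

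\subsection{Expansion along the manifold}

Identify $S$ with $S_1+\ii S_2$, so that $S'=-\ii S+O(K)$. For integers $s\ge0$ let
\[
\Sigma_s=\bigl\{\vartheta\bigm||S-(-\ii)^se^{\ii\pi/4}R|\le R/10\bigr\}\,.
\]
A \emph{step} is a solution of \eqref{eq:model} on $[0,\pi/2]$ starting from some $\vartheta\in\Sigma_s$. During a step, $|S|$ is comparable to $R$ and $\arg S$ decreases at speed $1+O(K/R)$. Exactly one component $S_i$ vanishes, and it does so at a single time $\tau_*$ with $|\tau_*-\pi/4|\le\frac18$. We call this $i$ the \emph{resonant} index. It depends only on $s$ and alternates with $s$. The other component has modulus $\gtrsim R$ throughout.

Let $\CA$ be the matrix of the linear system obtained from \eqref{eq:model} by dropping the sine terms. With $i$ the resonant index, we attach to $\vartheta$ a number, a vector and a linear form:
\[
\kappa=K\int_0^{\pi/2}\cos\theta_i\,d\tau\,,\qquad u=e^{(\pi/2-\tau_*)\CA}\partial_{S_i}\,,\qquad\ell(\xi)=\bigl(e^{\tau_*\CA}\xi\bigr)_{\theta_i}\,.
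\]
Both $u$ and $\ell$ have norm comparable to $1$.

\begin{lem}\label{lem:kick}
\begin{enumerate}[label=(\alph*)]
\item The derivative of the time-$\pi/2$ map of \eqref{eq:model} at $\vartheta\in\Sigma_s$ is $\kappa\,u\otimes\ell+O(1)$. The linearised flow between any two times of a step is bounded by $n^C$.
\item One has $|\kappa|\ge n^7$ outside a subset of $\Sigma_s$ of relative volume $O(n^{-3})$.
\item If $u$ is attached to a point of $\Sigma_s$ and $\tilde\ell$ to a point of $\Sigma_{s+1}$, then $|\tilde\ell(u)|\gtrsim n^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $i$ be the resonant index and $i'$ the other one.

(a) Put
\[
\Gamma_i(\tau)=K\int_0^\tau\cos\theta_i-\kappa1_{\tau>\tau_*}\,,\qquad\Gamma_{i'}(\tau)=K\int_0^\tau\cos\theta_{i'}\,.
\]
By Lemma~\ref{lem:osc}, $\kappa$ and both of these functions are $O(n^{11})$. Their $L^1$ norms and their values at $\pi/2$ are $O(n^{-37})$. The linearised equation is
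\[
\xi'=\CA\xi+K\sum_{h=1,2}\cos\theta_h\;\xi_{\theta_h}\partial_{S_h}\,.
\]
Let $M=\sup_\tau|\xi(\tau)|$, and note that $|\xi_{\theta_h}'|\lesssim M$. Variation of constants and an integration by parts give
\begin{equation}\label{eq:duhamel}
\begin{aligned}
\xi(\tau)&=e^{\tau\CA}\xi(0)+\kappa1_{\tau>\tau_*}\xi_{\theta_i}(\tau_*)\,e^{(\tau-\tau_*)\CA}\partial_{S_i}\\
&\qquad+\sum_h\Gamma_h(\tau)\xi_{\theta_h}(\tau)\partial_{S_h}+O(n^{-37}M)\,.
\end{aligned}
\end{equation}
The sum has no $\theta$-components. Taking $\tau=\tau_*$ therefore yields
\[
\xi_{\theta_i}(\tau_*)=\ell(\xi(0))+O(n^{-37}M)\,.
\]
The $\theta$-components of \eqref{eq:duhamel} now give $|\xi_{\theta_h}(\tau)|\lesssim n^{11}(|\xi(0)|+n^{-37}M)$. The full identity then gives $M\lesssim n^{22}(|\xi(0)|+n^{-37}M)$, whence $M\lesssim n^{22}|\xi(0)|$. Inserting these bounds in \eqref{eq:duhamel} at $\tau=\pi/2$ proves the first claim. The second follows from the bound on $M$, since the linearised flow has determinant one.

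(b) We have $\theta_i'(\tau_*)=0$ and $\theta_i''=\Lambda+O(K+R|\tau-\tau_*|)$, where $\Lambda=\pm a_iS_{i'}(\tau_*)$ satisfies $R/n\lesssim|\Lambda|\lesssim R$. Thus, for $|\tau-\tau_*|\le n^{-40}$,
\[
\theta_i(\tau)=\theta_i(\tau_*)+\tfrac12\Lambda(\tau-\tau_*)^2+O(n^{-20})\,.
\]
The rest of the step contributes $O(n^2)$ to $\kappa$, by Lemma~\ref{lem:osc}. The corresponding tails of the Fresnel integral contribute $O(Kn^{40}/|\Lambda|)=O(n)$. Hence
\[
\kappa=K\sqrt{2\pi/|\Lambda|}\,\cos\bigl(\theta_i(\tau_*)\pm\pi/4\bigr)+O(n^2)\,.
\]
The prefactor is $\gtrsim n^{10}$, so $|\kappa|<n^7$ forces the cosine to be $O(n^{-3})$.

It remains to express $\theta_i(\tau_*)$ in terms of the initial point. Suppose that $i=1$; for $i=2$ use $\theta_2-a_2S_1$ in the same way. Since $(\theta_1+a_1S_2)'=a_1K\sin\theta_2$, Lemma~\ref{lem:osc} shows that $\theta_1+a_1S_2$ varies by $O(n^{-38})$ during the step. The function $\frac12|S|^2+\sum_hKa_h^{-1}\cos\theta_h$ is conserved, so $|S|$ varies by $O(n^{-39})$. As $S_2(\tau_*)=\pm|S(\tau_*)|$, with a sign depending only on $s$, we find
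\[
\theta_1(\tau_*)=\theta_1(0)+a_1\bigl(S_2(0)\mp|S(0)|\bigr)+O(n^{-38})\,.
\]
For fixed $S(0)$ and $\theta_2(0)$, the exceptional values of $\theta_1(0)$ thus have measure $O(n^{-3})$.

(c) The number $\tilde\ell(u)$ is the $\theta_{i'}$-component of $e^{t\CA}\partial_{S_i}$ for some $t$ with $|t-\pi/2|\le\frac14$. This component is $\pm a_{i'}(1-\cos t)$.
\end{proof}

\subsection{Control of the transverse directions}

A step lasts for a time of order $R$, so even a weak transverse instability would ruin the construction. We first exclude resonant instabilities of the oscillating modes.

\begin{lem}\label{lem:fast}
Let $z\in\ker L$ be supported on the diagonal points and on $(\pm c,\pm N)$, $(\pm N,\pm c)$.
\begin{enumerate}[label=(\alph*)]
\item The operator $M_z$ vanishes on $\CE_{\rm mid}$ and is skew on $\CE_{\rm ch}$.
\item Its restriction to $\CE_p\oplus\CE_q$ depends only on the diagonal components of $z$.
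\item Let $z^0$ equal $1$ at $\pm k_0$ and $0$ elsewhere. Then $M_{z^0}$ is skew on $\CE_p\oplus\CE_q$ for some inner product independent of $n$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The difference of two midpoints lies in $N\Z^2$, where $z$ vanishes. This proves the first claim.

Let now $\xi\in\CE_{\rm ch}$ and $\xi(t)=e^{tL}\xi$. Polarising the conservation of $\sum m_k|w_k|^2$ gives $2\langle B(z,\xi(t)),\xi(t)\rangle=-\langle B(\xi(t)),z\rangle$. It is thus enough to show that $B(\xi(t))_k$ has time average zero for every $k$ in the support of $z$. The argument works for any real $P,Q$ with $P^2+Q^2=1$, so by the symmetries of the square we may take $k=(c,N)$ or $k=(i,i)$ with $i>0$. On a chain with centre $\mu$ and frequency $\hat\omega$ we have $\ddot\xi=-\hat\omega^2\xi$. Its side components therefore satisfy
\begin{equation}\label{eq:side}
\xi_{\mu+g}=-\hat\omega^{-2}w^*_g\,(g\times\mu)\,m_\mu\,\dot\xi_\mu\,.
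\end{equation}

The decompositions of $(c,N)$ into two points of chains are $(i,0)+(c-i,N)$. The two chains have frequencies $\hat\omega_{|i|}$ and $\hat\omega_{i'}$, where $i'=N-|c-i|$ and $|i|+i'\le N+2$. By Lemma~\ref{lem:freq}(a), the product averages to zero unless $i'=|i|$. In that case $i$ and $c-i$ have opposite signs, so $(c-i,N)$ belongs to the chain with centre $\mu=(i,0)$. By \eqref{eq:side} the product is a multiple of $\xi_\mu\dot\xi_\mu$, which also averages to zero.

The point $(i,i)$ has four decompositions into two points of chains. For $(i,0)+(0,i)$ and $(i-N,N)+(N,i-N)$, the summands have equal length and $\beta=0$. The other two are $\mu+(\mu'+p)$ and $\mu'+(\mu+p)$, where $\mu=(i-N,0)$ and $\mu'=(0,i-N)$. They are mirror images, so $\beta(\mu,\mu'+p)=-\beta(\mu',\mu+p)$ and $p\times\mu'=-p\times\mu$. By \eqref{eq:side}, their total contribution is a multiple of $\xi_\mu\dot\xi_{\mu'}+\xi_{\mu'}\dot\xi_\mu$, which averages to zero.

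(b) By \eqref{eq:Mz} and symmetry, it suffices to consider the coupling from $-l$ to $l'$, where $l+l'=(c,N)$, the points $l,l'$ both belong to $\CE_p$ or both to $\CE_q$, and $\omega_l=\omega_{l'}$. The second coordinates of $l$ and $l'$ are positive, so their first coordinates have the same sign. This forces $c=2$, $l=(1,i)$ and $l'=(1,N-i)$. By Lemma~\ref{lem:freq}(b) we get $l=l'$. Then $l$ is parallel to $(c,N)$ and the coupling coefficient vanishes.

(c) Suppose that $l$ and $l+k_0$ both belong to $\CE_p$. Then $c=2$, and $l$ is $(1,N-1)$ or $(1-N,-1)$. In both cases $|l|=|l+k_0|$ and $\beta(k_0,l)=-\beta(-k_0,l+k_0)$. So the compression of $B(z^0,\cdot)$ to $\CE_p$ is skew for $\langle\cdot,\cdot\rangle$, and by \eqref{eq:Mz} so is $M_{z^0}$.

Suppose next that $l$ and $l+k_0$ both belong to $\CE_q$. They cannot lie in the same quadrant, as this would make them diagonal points. So $l$ is in the second quadrant and $l+k_0$ is in the fourth. Both are then shorter than $k_0$, and
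\begin{equation}\label{eq:product}
\beta(k_0,l)\,\beta(-k_0,l+k_0)=-(k_0\times l)^2(m_l-m_{k_0})(m_{l+k_0}-m_{k_0})<0\,.
\end{equation}
Label the pairs $\{k,k-q\}$ by their point $k$ in the fourth quadrant. The coupling just described joins the pair $k=l+q$ to the pair $k-(c,-c)$, through one component of each. An eigenspace of $L$ in the complexification of $\CE_q$ has a basis containing at most one eigenvector from each pair. In this basis, $M_{z^0}$ is a direct sum of tridiagonal matrices with zero diagonal. The spectral projections of a pair have diagonal entries $\frac12$, so the product of two opposite off-diagonal entries is a quarter of \eqref{eq:product}. A tridiagonal matrix with zero diagonal and negative such products is skew-Hermitian for a diagonal inner product, whose weights are chosen one after another. None of these choices depends on $n$.
\end{proof}

\begin{lem}\label{lem:transverse}
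Along a step, the linearisation of the averaged equation is block upper triangular in $(\vartheta,\eta_1,\dots,\eta_4)$. For suitable Euclidean norms, uniformly equivalent to the standard ones, the diagonal blocks of its flow corresponding to $\eta_1,\dots,\eta_4$ have norm at most $1+C/n$ between any two times of the step.
\end{lem}

\begin{proof}
By \eqref{eq:Mz}, the variation of $\eta_4$ decouples from the others. On $\CE_{\rm ch}\oplus\CE_{\rm mid}$ its norm is conserved, by Lemma~\ref{lem:fast}(a). On $\CE_p\oplus\CE_q$, Lemma~\ref{lem:fast}(b) shows that the generator in slow time is the sum of $Rw_{k_0}M_{z^0}$ and of terms $C_\pm e^{\pm\ii\theta_i/2}$, with constant matrices of norm $\lesssim R\rho_i^*\lesssim n^{31}$. The first operator is bounded, and it is skew by Lemma~\ref{lem:fast}(c). Lemma~\ref{lem:linear} gives the claim for $\eta_4$.

For $\eta_3$ we go through the list of triads. The only triads with one outer and two core members are those of type (II) with $i=c$, and they do not act on the outer member. So the linearised equation for $\eta_3$ is closed. It contains two kinds of terms. The triads of type (II) whose diagonal member is one of $x_1,y_1,x_2,y_2$ conserve the norm. The triads of type (I) containing $k_0$ have $i=c<i'=N-c$, so their coefficients in slow time are $O(RP|w_{k_0}|)=O(1/n)$. This gives the claim for $\eta_3$.

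The set $\{\eta_2=\eta_3=\eta_4=0\}$ is invariant, and $\eta_1$ is conserved on it. This gives the rest of the triangular structure and shows that the diagonal block for $\eta_1$ is the identity.

For $\eta_2$, use the variables $\chi_0=\im V+\ii\im H$ and
\[
\chi_1=\sqrt{\alpha_1}\im x_1+\ii\sqrt{\alpha_2}\im y_1\,,\qquad\chi_2=\sqrt{\alpha_1}\re x_2+\ii\sqrt{\alpha_2}\re y_2\,.
\]
Linearising \eqref{eq:core} gives, in slow time,
\[
\chi_0'=-\ii\chi_0+\cdots\,,\qquad\chi_1'=\tfrac\ii2a_1S_2\,\chi_1+\cdots\,,\qquad\chi_2'=\tfrac\ii2a_2S_1\,\chi_2+\cdots\,.
\]
The omitted terms are real-linear couplings between $\chi_0$ and $\chi_i$ for $i=1,2$. Their coefficients are constants of size $O(n^{31})$ times $e^{\pm\ii\theta_i/2}$. Remove the rotations of $\chi_1$ and $\chi_2$ by multiplying them by phase factors. The coefficients then have phases with derivatives $\frac12a_i(\pm S_1\pm S_2)$, and Lemma~\ref{lem:linear} applies.
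\end{proof}

We combine the tangential and transverse estimates in a form that allows for perturbations. Let $X$ be the vector field $R\bar B(w,w)$, written in the coordinates $(\vartheta,\eta)$.

\begin{lem}\label{lem:step}
There are a constant $b>100$ and a norm with $|\eta|\le|\eta|_*\le n^C|\eta|$ such that the following holds. Let $\tilde X(\tau,\cdot)$ be a vector field within $n^{-2b}$ of $X$ in $C^1(\mathcal U)$, uniformly in $\tau$. If $\vartheta\in\Sigma_s$ and $|\eta|_*\le n^{1-b}$, then the trajectory of $\tilde X$ from $(\vartheta,\eta)$ stays in $\mathcal U$ up to time $\pi/2$. Its endpoint $(\tilde\vartheta,\tilde\eta)=\Psi(\vartheta,\eta)$ satisfies
\[
|\tilde S+\ii S|\lesssim K\,,\qquad|\tilde\eta|_*\le(1+C/n)|\eta|_*+n^{-b-1}\,,\qquad D\Psi=\kappa\,u\otimes\ell+O(1)\,.
\]
Here $\kappa,u,\ell$ are attached to $\vartheta$, and tangent vectors carry the norm $\|\xi\|=|\xi_\vartheta|+|\xi_\eta|_*$.
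\end{lem}

\begin{proof}
The first two derivatives of $X$ are bounded by $n^C$ on $\mathcal U$. Let $Y(\tau)$ be its trajectory from $(\vartheta,0)$. By Lemmas~\ref{lem:kick}(a) and~\ref{lem:transverse} and variation of constants, the linearised flow along $Y$ is bounded by $n^{C_0}$ between any two times, for some $C_0=C_0(N)$. Put
\[
|\eta|_*=\sum_{i=1}^4n^{i(C_0+1)}|\eta_i|\,,
\]
using the norms of Lemma~\ref{lem:transverse}. With these weights, all blocks above the diagonal have norm $O(1/n)$. So the linearised time-$\pi/2$ map $\Phi$ along $Y$ satisfies
\[
|(\Phi\xi)_\eta|_*\le(1+C/n)|\xi_\eta|_*\,,\qquad\Phi=\kappa\,u\otimes\ell+O(1)\,.
\]

The difference $\Delta$ between the trajectory of $\tilde X$ and $Y$ solves the linearised equation with a source of size $O(n^C|\Delta|^2+n^{-2b})$. For large $b$, variation of constants and a continuity argument give $|\Delta|\le n^{C-b}$, and then
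\[
\Psi(\vartheta,\eta)=Y(\pi/2)+\Phi(0,\eta)+O(n^{C-2b})\,.
\]
The coefficients of the two variational equations differ by at most $n^{C-b}$, so in the same way $D\Psi=\Phi+O(n^{C-b})$. The exponents $C$ do not depend on $b$, and it suffices to take $b$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:euler}}

We first reduce \eqref{eq:perturbed} to the setting of Lemma~\ref{lem:step}. Let $\delta$ be a negative power of $n$, to be fixed in a moment, and assume that $F$ and $D_wF$ are bounded by $\delta^3$. Write
\[
w(t)=w^*+\delta\,e^{tL}U(\tau)\,,\qquad\tau=\delta t/R\,.
\]
Since $|w^*|=\sqrt2$, we have $|w|<2$ as long as $U$ stays in a fixed ball. The equation becomes
\begin{equation}\label{eq:U}
U'=RB_\tau(U)+R\delta^{-2}e^{-tL}F(t,w)\,,\qquad B_\tau(U)=e^{-tL}B(e^{tL}U)\,.
\end{equation}
By \eqref{eq:divisors}, $B_\tau(U)-\bar B(U,U)$ is a finite sum of bounded quadratic maps multiplied by $e^{\ii\lambda R\tau/\delta}$, with $|\lambda|\gtrsim n^{-2}$. The quadratic map
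\[
\mathcal G_\tau(U)=R\int_0^\tau\bigl(B_\sigma(U)-\bar B(U,U)\bigr)\,d\sigma
\]
therefore has coefficients $O(n^2\delta)$, uniformly in $\tau$. The variable $\tilde U=U-\mathcal G_\tau(U)$ satisfies
\[
\tilde U'=R\bar B(U,U)-R\,D\mathcal G_\tau(U)B_\tau(U)+R\delta^{-2}\bigl(1-D\mathcal G_\tau(U)\bigr)e^{-tL}F\,.
\]
On any fixed ball, the right-hand side differs from $R\bar B(\tilde U,\tilde U)$ by $O(Rn^2\delta)$ in $C^1$. We can thus fix $\delta=n^{-C}$ so that, in the coordinates $(\vartheta,\eta)$, the equation for $\tilde U$ is within $n^{-2b}$ of $X$ in $C^1(\mathcal U)$. Set $T=n\pi R/(2\delta)$, and let $(\vartheta_s,\eta_s)$ be the coordinates of $\tilde U(s\pi/2)$ for $0\le s\le n$.

We take initial conditions in
\[
\mathcal O=\bigl\{|S-e^{\ii\pi/4}R|\le R/20\,,\ |\eta|_*\le n^{-b}\bigr\}\,.
\]
Since $nK\ll R$, induction and Lemma~\ref{lem:step} show that the trajectory stays in $\mathcal U$ and that, for all $s\le n$,
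\[
(\vartheta_s,\eta_s)\in\mathcal O_s=\Sigma_s\times\{|\eta|_*\le Cn^{-b}\}\,.
\]

Next we discard the trajectories that receive a weak kick. The Lebesgue measures of $\mathcal O_s$ and $\mathcal O$ are comparable. By Lemma~\ref{lem:kick}(b), the part of $\mathcal O_s$ where $|\kappa|<n^7$ has relative measure $O(n^{-3})$. The right-hand side of \eqref{eq:U} has divergence $O(R\delta^2)$, and $U\mapsto\tilde U$ is $C^1$-close to the identity. Hence each map $\tilde U(0)\mapsto\tilde U(s\pi/2)$ is injective with Jacobian in $[\frac12,2]$. Summing over $s$, we find that outside a subset of $\mathcal O$ of relative measure $O(n^{-2})$,
\[
|\kappa(\vartheta_s)|\ge n^7\qquad\text{for all }s<n\,.
\]

Fix such a trajectory, and write $\kappa_s,u_s,\ell_s$ for the objects attached to $\vartheta_s$. Suppose that a tangent vector $\xi_s$ satisfies $|\ell_s(\xi_s)|\ge n^{-2}\|\xi_s\|$. By Lemma~\ref{lem:step}, its image under the next step is
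\[
\xi_{s+1}=\kappa_s\ell_s(\xi_s)\bigl(u_s+O(n^{-5})\bigr)\,.
\]
Thus $\|\xi_{s+1}\|\ge n^4\|\xi_s\|$, and Lemma~\ref{lem:kick}(c) gives $|\ell_{s+1}(\xi_{s+1})|\ge n^{-2}\|\xi_{s+1}\|$. The hypothesis holds at $s=0$ for $\xi_0=\partial_{\theta_i}$, with $i$ the resonant index. It follows that $\|\xi_n\|\ge n^{4n}$.

Returning to the variable $w$ changes norms and volumes by at most a fixed power of $n$. We conclude that $\|\partial w(T)/\partial w(0)\|\ge n^{4n-C}\ge e^n$ on a set of initial conditions of Lebesgue measure at least $n^{-C}$.\qed

\section{Appendix}\label{sec:appendix}

\begin{lem}\label{lem:freq}
Let $N\ge200$.
\begin{enumerate}[label=(\alph*)]
\item If $0<i<i'<N$ and $i+i'\le N+2$, then $\hat\omega_i<\hat\omega_{i'}$.
\item If $2\le i<N/2$, then $\omega_{(1,i)}<\omega_{(1,N-i)}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We have $4\hat\omega_i^2=\phi(i/N)$, where
\[
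\phi(x)=\frac{x(2-x)(2-x^2)}{1+(1-x)^2}\,.
\]
On $(0,0.6]$ the denominator decreases, and the numerator increases because
\[
\frac1x\ge\frac53>\frac57+\frac{30}{41}\ge\frac1{2-x}+\frac{2x}{2-x^2}\,.
\]
This settles the case $i'/N\le0.6$. Otherwise $i/N\le0.41$, so $\phi(i/N)\le\phi(0.41)<0.9$. On the other hand $\phi\ge1$ on $[0.6,1]$: with $y=1-x\le0.4$, the numerator minus the denominator is $y(2-3y-2y^2+y^3)\ge0$.

(b) With $h=1/N$ and $x=i/N$,
\[
4\omega_{(1,i)}^2=\frac{(i-1)^2}{1+i^2}\,\psi(x)\,,\qquad\psi(x)=(2-h^2-x^2)\,\frac{2-(1-h)^2-(1-x)^2}{(1-h)^2+(1-x)^2}\,.
\]
The first factor increases with $i$. Moreover $\psi(x)/\psi(1-x)=\Theta(x^2)/\Theta((1-x)^2)$, where
\[
\Theta(t)=\bigl((1-h)^2+t\bigr)\,\frac{2-h^2-t}{2-(1-h)^2-t}
\]
is a product of two positive increasing functions on $[0,1]$. Hence $\psi(x)<\psi(1-x)$ for $x<\frac12$.
\end{proof}

For the last two lemmas we fix a step. We call $\psi\colon[0,\pi/2]\to\R$ an \emph{admissible phase} if $\psi'=\sigma_1S_1+\sigma_2S_2$ for a constant vector $\sigma$ with $n^{-1}\lesssim|\sigma|\lesssim1$.

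\begin{lem}\label{lem:osc}
Let $\psi$ be an admissible phase. There is $\tau_0\in[0,\pi/2]$, equal to the zero of $\psi'$ if there is one, such that $e^{\ii\psi}=G'+E$ with
\[
|G(\tau)|\lesssim n^{-50}\wedge\frac{n^{-99}}{|\tau-\tau_0|}\,,\qquad|E(\tau)|\lesssim1\wedge\frac{n^{-98}}{|\tau-\tau_0|^2}\,.
\]
In particular $\int|E|\lesssim n^{-49}$, $\int|G|\lesssim n^{-98}$, and for every interval $I\subset[0,\pi/2]$,
\[
\Bigl|\int_Ie^{\ii\psi}\,d\tau\Bigr|\lesssim n^{-49}\wedge\frac{n^{-98}}{\operatorname{dist}(\tau_0,I)}\,.
\]
If $|\psi'|\gtrsim R/n$ throughout the step, then this integral is $O(n^{-98})$.
\end{lem}

\begin{proof}
We have $|\psi''|\lesssim R$. The argument of $S$ sweeps an arc of length less than $3\pi/4$ at speed close to $1$. Hence $|\psi'(\tau)|\gtrsim n^{-1}R|\tau-\tau_0|$, where $\tau_0$ minimises $|\psi'|/|S|$. Take
\[
G=\frac{-\ii\psi'e^{\ii\psi}}{\psi'^2+R}\,,\qquad\text{so that}\qquad|G|\le\frac1{\sqrt{\psi'^2+R}}\,,\quad|E|\le\frac{R+|\psi''|}{\psi'^2+R}\,.
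\]
All the claims follow, since $R=n^{100}$.
\end{proof}

\begin{lem}\label{lem:linear}
Let $A_0$ be a skew matrix of norm $O(1)$. Let $\mathcal C(\tau)=\sum_hC_he^{\ii\psi_h(\tau)}$ be a sum of $O(1)$ terms, with admissible phases and constant matrices of norm $O(n^{31})$. Then the flow of $\xi'=(A_0+\mathcal C)\xi$ between any two times of the step has norm $1+O(n^{-18})$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:osc}, $\mathcal C=G'+E$ for matrix-valued functions with $\sup\|G\|\lesssim n^{-19}$, $\int\|G\|\lesssim n^{-67}$ and $\int\|E\|\lesssim n^{-18}$. The vector $\tilde\xi=(1-G)\xi$ satisfies
\[
\tilde\xi'=A_0\tilde\xi+\bigl(E+A_0G-GA_0-G\mathcal C\bigr)(1-G)^{-1}\tilde\xi\,.
\]
The norm of the bracket has integral $O(n^{-18})$. Since $A_0$ is skew, Gronwall's inequality concludes the proof.
\end{proof}

\end{document}
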